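\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title[Proper maps and immersions of low codimension]{Proper maps and immersions of low codimension into Stein manifolds with density property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
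It is shown that every continuous map from a Stein manifold of dimension $d$ to a Stein manifold of dimension $n>d$ with the (volume) density property is homotopic to a proper holomorphic map. If $n\geq\max\{3d/2,d+3\}$, this map can be made an immersion. For $d\geq5$ this is the Eliashberg--Gromov--Sch\"urmann bound for Euclidean targets; the previous bound was $n\geq2d$. The proof uses a Runge theorem for locally biholomorphic maps. As an application, every parallelizable Stein manifold of dimension $n$ immerses holomorphically into $\CC^n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Stein manifold of dimension $d$ admits a proper holomorphic map into $\CC^{d+1}$ and, by Eliashberg--Gromov \cite{EG} and Sch\"urmann \cite{Sch}, a proper holomorphic immersion into $\CC^{\lfloor(3d+1)/2\rfloor}$. We extend the first statement, and for $d\geq5$ the second, to all Stein targets with the density or volume density property.

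\begin{theorem*}[\ref{thm:main}]
Let $X$ be a Stein manifold of dimension $n$ with the density or volume density property, let $S$ be a Stein manifold of dimension $1\leq d<n$, and let $f:S\to X$ be continuous.
\begin{itemize}
\item[(a)] The map $f$ is homotopic to a proper holomorphic map.
\item[(b)] If $n\geq\max\{3d/2,d+3\}$, this map can be chosen to be an immersion.
\item[(c)] It can be chosen to be an immersion if $n\geq2d$, and an embedding if $n>2d$.
\end{itemize}
If $f$ is proper, then the homotopy can be chosen proper.
\end{theorem*}

Part (c) is known. Andrist and Wold \cite{AW} constructed proper immersions and embeddings for $d=1$. The case $n>2d$ is due to Andrist, Forstneri\v c, Ritter and Wold \cite{AFRW}, and the case $n=2d$ to Forstneri\v c \cite{F19}. Our main motivation is the question, recorded in \cite[after Theorem 8.7]{FK}, whether these dimensions can be lowered. Part (b) lowers the immersion dimension for every $d\geq4$. It is optimal for even $d\geq6$, because Forster \cite{Fo} found Stein $d$-folds which do not immerse into $\CC^{\lfloor3d/2\rfloor-1}$. We do not lower the embedding dimension, and in the range $n\geq3d/2$ the immersion problem remains open for the three pairs $(d,n)=(2,3),(3,5),(4,6)$.

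\medskip

Secondly, part (a) is optimal, since the ball of $\CC^n$ has no proper holomorphic map to $\CC^n$. The closest earlier results are those of Forstneri\v c and Ritter \cite{FR} for the target $\CC^n$, and of Drinovec Drnov\v sek and Forstneri\v c \cite{DF} for strongly pseudoconvex sources. For $d<n<2d$ the latter assume that the Morse indices of an exhaustion of the target are at most $2(n-d)$. In Section \ref{sec:crit} we cross critical points of any index.

\medskip

Thirdly, the method of \cite{AW,AFRW} moves embedded pieces of the source by automorphisms, whereas for $n<2d$ the double locus has positive dimension. We get around this by a Runge theorem for locally biholomorphic maps (Theorem \ref{thm:etale}). Its proof adapts a strategy introduced by OpenAI \cite{OAI} for K3 surfaces and developed by An, Du, Guo, Wang and Xie \cite{ADGWX}. They extend ordinary holomorphic maps first in one variable, then from polydiscs by means of polynomial coordinates with thin boundary fibres, and finally from convex sets. We show that this can be done without creating critical points. Here is a consequence.

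\begin{theorem*}[\ref{thm:hprinciple}]
Let $X$ be a Stein manifold of dimension $n\geq2$ with the density or volume density property, and let $S$ be a Stein manifold with $\dim S\leq n$. A continuous map $f:S\to X$ is homotopic to a holomorphic immersion if and only if there is an injective map of complex vector bundles $TS\to f^*TX$. In particular, every parallelizable Stein $n$-fold immerses holomorphically into $\CC^n$.
\end{theorem*}

For $X=\CC^n$ and $\dim S<n$ this is due to Gromov and Eliashberg \cite{GE}. The equidimensional case was reduced to a Runge problem in \cite{F03} and, to our knowledge, has remained open.

\section{Density property and notation}

Throughout, $S$ and $X$ are connected Stein manifolds of dimensions $d\geq1$ and $n\geq2$. We embed $X$ properly in a Euclidean space, measure distances there, and fix a holomorphic retraction $\mathrm r$ of a neighbourhood onto $X$. A \emph{Runge compact} is a compact set equal to its holomorphic hull. The word \emph{convex} has its linear meaning, \emph{\'etale} means locally biholomorphic, and $\DD_R=\{|t|<R\}$. We use the Oka--Weil theorem and Rossi's local maximum principle \cite{St} freely.

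\begin{definition}[Varolin \cite{V}]
The manifold $X$ has the \emph{density property} if its complete holomorphic vector fields generate a dense Lie subalgebra of the algebra of all holomorphic vector fields. It has the \emph{volume density property} if the same holds within the algebra of fields preserving a holomorphic volume form $\omega$.
\end{definition}

We need the following form of the Anders\'en--Lempert theorem; see \cite{FRo,V} and \cite[Section 2]{AW}.

\begin{theorem}\label{thm:AL}
Let $X$ have the density (resp.\ volume density) property. Let $K,Z\subset X$ be disjoint compacts, where $Z$ has a basis of contractible Stein neighbourhoods. Let $\varphi_t$ be a smooth isotopy of injective holomorphic (resp.\ volume preserving) maps from a neighbourhood of $Z$ to $X\setminus K$, such that $\varphi_0=\id$ and every $K\cup\varphi_t(Z)$ is Runge. Then there are automorphisms of $X$ converging to $\varphi_1$ near $Z$ and to the identity near $K$.
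\end{theorem}

Compacts $A,B$ in a complex manifold form a \emph{Cartan pair} if $A\cup B$ has a basis of Stein neighbourhoods and $\ol{A\setminus B}\cap\ol{B\setminus A}=\emptyset$.

\begin{theorem}[{\cite[Theorem 4.1]{F03}}]\label{thm:split}
Let $(A,B)$ be a Cartan pair. If holomorphic maps $\gamma_j$ converge to the identity on a neighbourhood of $A\cap B$, then for large $j$ we have $\gamma_j=\beta_j\circ\alpha_j^{-1}$ on a fixed neighbourhood of $A\cap B$. Here $\alpha_j$ and $\beta_j$ are injective holomorphic maps converging to the identity on fixed neighbourhoods of $A$ and $B$.
\end{theorem}

Suppose that $F_j$ and $G_j$ are \'etale on fixed neighbourhoods of $A$ and $B$, and that $F_j=G_j\circ\gamma_j$. Then $F_j\circ\alpha_j$ and $G_j\circ\beta_j$ define an \'etale map near $A\cup B$. We call this \emph{gluing}. Such $\gamma_j$ exist if $F_j$ and $G_j$ converge to the same \'etale map near $A\cap B$. The theorem also holds with the factors in the opposite order, $\gamma_j=\beta_j^{-1}\circ\alpha_j$. The iteration in \cite{F03} proves this as well, since the two equations have the same linearization and a quadratic remainder.

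We recall how a Stein manifold is built up; see \cite[Sections 3.10, 3.11, 5.10, 5.11]{F17}. A pair of Runge compacts $K\subset K'$ is \emph{non-critical} if $K=\{\tau\leq a\}$ and $K'=\{\tau\leq b\}$, where $\tau$ is smooth and strongly plurisubharmonic near $K'$ and has no critical values in $[a,b]$.

\begin{itemize}
\item[(A)] In a non-critical pair, $K'$ arises from $K$ by finitely many \emph{convex bumps} $K\subset K\cup B$. For each bump there are convex bodies $C\subset B\subset B^+$ in a chart such that $C=K\cap B^+$, $(K,B^+)$ is a Cartan pair with Runge union, and $\ol{B\setminus C}$ lies in the interior of $B^+$. The set $B^+$ is obtained by using a slightly larger bump function. By Rossi's principle, $K\cup Q$ is Runge for every compact convex $Q$ with $C\subset Q\subset B^+$.
\item[(B)] Every Runge compact has arbitrarily small neighbourhoods which are regular sublevel sets of a strongly plurisubharmonic Morse exhaustion $\tau$ with the following property. Let $c$ be a critical value and $\delta>0$ small. Then there are $0<\delta'<\delta$ and a \emph{core disc} $E$ attached to $\{\tau\leq c-\delta'\}$, with Runge union, where $E$ lies in the real subspace of a small coordinate ball. Moreover, there is a Runge compact $K^*$ with
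\[
\{\tau\leq c-\delta\}\subset K^*\subset\{\tau\leq c-\delta'\}\cup E
\]
which has arbitrarily small neighbourhoods forming a non-critical pair with a compact between $\{\tau\leq c+\delta\}$ and $\{\tau\leq c+3\delta\}$.
\end{itemize}

We also use Mergelyan's theorem for manifold-valued maps on the union of a Runge compact and a totally real disc, provided the union is Runge \cite[Section 3.8]{F17}. \emph{General position} for a map $f$ holomorphic near a Runge compact refers to Sard's theorem for the family $\mathrm r(f+p)$. Here $p$ is a small polynomial map of degree at most $5$ in the coordinates of an embedding of $S$. This family submerses onto the $1$-jets at any three distinct points.

\begin{definition}
A triple $(f,A,K)$ is \emph{admissible} if $f:S\to X$ is proper and continuous, $f$ is holomorphic near the Runge compact $A\subset S$, and $K\subset X$ is a compact with $f^{-1}(K)\subset A^\circ$. A \emph{deformation relative to $(A,K)$} is a compactly supported homotopy $f_t$ with $f_0=f$, such that $f_t^{-1}(K)\subset A^\circ$ and $f_t$ is close to $f$ on $A$ for all $t$. Whenever we assert that a deformation exists, it is understood that the closeness can be prescribed.
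\end{definition}

Admissibility persists if $K$ is slightly enlarged. If $A\subset A'$ and $K\subset K'$, then a sufficiently close deformation relative to $(A',K')$ is one relative to $(A,K)$. Thus deformations can be composed.

\section{Approximating local biholomorphisms}

In this section $X$ has the density or volume density property, and $K\subset X$ is a Runge compact, possibly empty. Our goal is to enlarge the set on which a map is holomorphic.

\begin{proposition}\label{prop:extend}
Let $(f,A,K)$ be admissible and let $A'\supset A$ be a Runge compact. Then $f$ can be deformed relative to $(A,K)$, with support in any given neighbourhood of $A'$, to a map holomorphic near $A'$. If $f$ is an immersion near $A$ and $n\geq3d/2$, the new map can be made an immersion near $A'$.
\end{proposition}

It rests on the following result.

\begin{theorem}\label{thm:etale}
Every \'etale map from a neighbourhood of a compact convex set $Q\subset\CC^n$ to $X\setminus K$ is a uniform limit on $Q$ of \'etale maps $\CC^n\to X\setminus K$. Moreover, $X\setminus K$ is an Oka manifold.
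\end{theorem}

The last assertion is due to Kusakabe \cite{Ku} for the density property; for $(\CC^*)^n$ see \cite{DGWX}. We write points of $\CC^n$ as $(t,w)\in\CC\times\CC^{n-1}$, and $P$ denotes a closed polydisc centred at $0\in\CC^{n-1}$.

\begin{lemma}\label{lem:line}
Let $F$ be an injective holomorphic map from a neighbourhood of $\{0\}\times P$ to $X\setminus K$ such that $K\cup F(\{0\}\times P)$ is Runge. Then there are $\delta>0$ and an open polydisc $P'\supset P$ such that, for every $R>\delta$, the map $F$ is a uniform limit on $\DD_\delta\times P'$ of \'etale maps $\DD_R\times P'\to X\setminus K$.
\end{lemma}

\begin{proof}
In the volume case write $F^*\omega=e^{h}\,dt\wedge dw$ and put $\kappa(t,w)=(\int_0^te^{h(s,w)}ds,\,w)$. This map fixes $\{0\}\times P$ and is injective near it. Replacing $h$ by polynomials, we approximate $\kappa$ by entire \'etale maps which preserve $w$. So it suffices to treat $F\circ\kappa^{-1}$, and we may assume that $F$ preserves volume.

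By the Oka--Weil theorem there are a Runge neighbourhood $K^+$ of $K$ and a neighbourhood $U$ of $\{0\}\times P$, with $F(\ol U)\cap K^+=\emptyset$, such that $K^+\cup F(Z)$ is Runge for every polynomially convex $Z\subset U$. Choose a closed polydisc $P_1$ with $P\subset P_1^\circ$, a small $\eps>0$ and a large $b>0$ such that $\ol\DD_{10/b}\times e^{10\eps}P_1\subset U$. The map
\[
\mu_b(t,w)=\big((e^{bt}-1)/b,\ e^{-bt}w_1,\ w_2,\dots,w_{n-1}\big)
\]
has Jacobian $1$. It sends the whole strip $\{|\re bt|\leq3\eps\}\times P_1$ into $Z=\ol\DD_{3/b}\times e^{3\eps}P_1$. Let $T$ be the translation by $\eps/b$ in $t$. Then $\mu_b\circ T=\lambda\circ\mu_b$, where
\[
\lambda(t,w)=\big(e^\eps t+(e^\eps-1)/b,\ e^{-\eps}w_1,\ w_2,\dots,w_{n-1}\big).
\]
Decreasing $\eps$ to $0$ in this formula gives a volume preserving isotopy of $Z$ in $U$. By Theorem \ref{thm:AL} there is an automorphism $\Lambda$ close to $F\lambda F^{-1}$ near $F(Z)$ and to the identity near $K^+$.

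Cover $\ol\DD_R\times P_1$ by finitely many pieces $\{|\re bt-k\eps|\leq2\eps/3\}$, $k\in\mathbb Z$. Near the $k$-th piece put
\[
G_k=\Lambda^k\circ F\circ\mu_b\circ T^{-k}.
\]
These maps are \'etale, and they omit $K^+$ if the approximation is close enough. The map $\Lambda F\mu_bT^{-1}$ is close to the fixed \'etale map $F\mu_b$, so it equals $F\mu_b\gamma$ with $\gamma$ close to the identity. Hence $G_{k+1}=G_k\circ T^k\gamma T^{-k}$ near the overlap of two consecutive pieces. The even and the odd pieces form a Cartan pair. Gluing gives an \'etale map $G$ from a neighbourhood of $\ol\DD_R\times P_1$ to $X\setminus K^+$ which is close to $F\mu_b$ on $\ol\DD_\delta\times P_1$, where $\delta=\eps/(2b)$.

On this last polydisc the maps $\mu_{sb}$, $0\leq s\leq1$, form a volume preserving isotopy in $U$ from the identity to $\mu_b$. The images are polynomially convex, because $\mu_{sb}$ maps $\DD_{2\delta}\times\CC^{n-1}$ biholomorphically onto the product of a simply connected domain and $\CC^{n-1}$. Theorem \ref{thm:AL} gives an automorphism $\Lambda'$ with $\Lambda'F$ close to $F\mu_b$ near the polydisc and $\Lambda'(K)\subset K^+$. Then $(\Lambda')^{-1}\circ G$ is the required approximation.
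\end{proof}

The next lemma uses a comb, as in the construction of holomorphic curves in \cite{AF}.

\begin{lemma}\label{lem:comb}
Let $Z\subset\CC^n$ be a compact convex set meeting $\{|t|<1\}$, let $0\leq r<1$, and let $F$ be an \'etale map from a neighbourhood of $Z_0=Z\cap\{r\leq|t|\leq1\}$ to a manifold $Y$. Assume one of the following:
\begin{enumerate}
\item Each slice $Z\cap\{t=a\}$, $|a|=1$, has a neighbourhood on which $F$ is a uniform limit of \'etale maps $\CC^n\to Y$.
\item $Z=\ol\DD_R\times P$, and for each $|a|=1$ the map $F(a+\cdot,\cdot)$ satisfies the conclusion of Lemma \ref{lem:line} with target $Y$.
\end{enumerate}
Then $F$ is a uniform limit on $Z_0$ of maps to $Y$ which are \'etale near $Z\cap\{|t|\geq r\}$.
\end{lemma}

\begin{proof}
Divide the unit circle by points $a_i$ into closed arcs so short that the part of $Z$ over the $i$-th arc lies in one of the given neighbourhoods, say $U_i$. Fix a point $t_0$ of the open unit disc in the projection of $Z$. The \emph{teeth} are long segments which start at the points $a_i$ and point away from $t_0$. By convexity, a tooth meets the projection of $Z$ only if $Z$ contains a point $(a_i,w^i)$; otherwise put $w^i=0$. The \emph{comb} is the union of $\ol\DD_1$ and the teeth.

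Let $g$ be a continuous real function on the comb which vanishes on $\ol\DD_1$ and decreases quickly to a very negative constant along each tooth. Put $c=0$ on $\ol\DD_1$ and $c=(1-e^g)w^i$ on the $i$-th tooth. Approximate $g$ and $c$ by polynomials, using Mergelyan's theorem, and define
\[
\theta(t,w)=\Big(\int_0^te^{g(s)}ds,\ e^{g(t)}w+c(t)\Big).
\]
In case (2) replace the second component by $w$. The map $\theta$ is entire and \'etale, and it is close to the identity on $Z_0$. It sends the part of $Z$ over the $i$-th tooth into a small neighbourhood of the slice over $a_i$.

Keep $\theta$ fixed. Let $A$ and $B$ be the parts of $Z\cap\{|t|\geq r\}$ where the distance from $t$ to the comb is at most $2\delta$ and at least $\delta$, respectively. This is a Cartan pair, and $B$ is a disjoint union of compacts $B_i$, one for each sector between consecutive teeth. For small $\delta$ the map $F\circ\theta$ is defined near $A$, and $\theta(A\cap B_i)\subset U_i$. By hypothesis, $F$ is a limit on $U_i$ of maps $\Phi_i$ which are \'etale on a fixed neighbourhood of $\theta(B_i)$. Glue $F\circ\theta$ to the maps $\Phi_i\circ\theta$.
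\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:etale}]
Put $Y=X\setminus K$.

\emph{1. Polydiscs.} After rescaling, $Q=\ol\DD_r^{\,n}$ with $r<1$, and $F$ is \'etale near $\ol\DD_1^{\,n}$. Let $P=\ol\DD_r^{\,n-1}$ and fix $r<r'<1$. Consider the automorphism $z=\Theta(s,w)$ given by
\[
z_1=s,\qquad z_{j+1}=z_j^N+w_j\quad(1\leq j<n),
\]
and the tube $T=\Theta(\CC\times P)$. As $N\to\infty$, we have $\Theta\to\id$ on $Q$. By descending induction on $j$, we have $|z_j|\leq1+o(1)$ on $T\cap\{|z_n|\leq1\}$. So $F$ is \'etale near this set.

Similarly, for large $N$ all $|z_j|$ exceed $r'$ on $T\cap\{|z_n|>r'\}$, because $|z_j|^N\geq|z_{j+1}|-r$. Now $z_n$ is a monic polynomial in $s$ of degree $k=N^{n-1}$, with derivative $\prod_{j<n}Nz_j^{N-1}$. Therefore $(z_n,w)$ is a connected $k$-fold covering map from this part of $T$ onto $\{|z_n|>r'\}\times P$, and $t=z_n^{1/k}$ and $w$ are coordinates on it.

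On a slice $\{t=a\}$ with $|a|=1$ we have $dz_n=0$ and
\[
dz_j=\frac{z_j\,(dz_{j+1}-dw_j)}{N(z_{j+1}-w_j)}.
\]
So the slice has diameter $O(1/N)$ in the coordinates $z$. It is polynomially convex, being a component of $T\cap\{z_n=a^k\}$. Each point of $\ol\DD_1^{\,n}$ has a neighbourhood on which $F$ is injective, and in which $K\cup F(Z)$ is Runge for all polynomially convex $Z$. By compactness, Lemma \ref{lem:line} applies to all these slices once $N$ is large.

Fix such an $N$, and note that all of the above holds for a slightly larger $P$. Lemma \ref{lem:comb} approximates $F$ on an annular part of the larger tube by maps which are \'etale out to any given value of $|z_n|$. Glue these to $F$ on the inner part of $T$. For every $R$ we get an \'etale map $F'$ near $T\cap\{|z_n|\leq R\}$ which is close to $F$ on $T\cap\{|z_n|\leq r'\}\supset\Theta(Q)$. Then $F'\circ\Theta$ is close to $F$ on $Q$ and \'etale near $\ol\DD_{R'}\times P$, where $R'\to\infty$ as $R\to\infty$.

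Thus any one radius of a polydisc can be enlarged at will. Repeating this with rapidly decreasing errors, we obtain in the limit an \'etale map $\CC^n\to Y$.

\emph{2. Convex sets.} We prove the first assertion for products $Q\times P$, where $Q\subset\CC^k$ is convex and $P\subset\CC^{n-k}$ is a polydisc, by induction on $k$. Step 1 is the case $k=0$. Choose a polydisc $Q_0\supset Q$ and nonconstant affine functions $\ell_1,\dots,\ell_m$ with $|\ell_j|<1$ on $Q$, and put $Q_j=Q_{j-1}\cap\{|\ell_j|\leq1\}$. We can arrange that $F$ is \'etale near $Q_m\times P$.

Take $t=\ell_j$ as a coordinate. Each slice of $Q_{j-1}\times P$ has arbitrarily small neighbourhoods which are products of a convex set in $\CC^{k-1}$ and a polydisc. So the inductive hypothesis gives condition (1) of Lemma \ref{lem:comb}, and that lemma with $r=0$ takes us from $Q_j\times P$ to $Q_{j-1}\times P$. After $m$ steps we apply Step 1.

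\emph{3. The Oka property.} Steps 1 and 2 use the target only through Lemma \ref{lem:line} for slices of small diameter. By what we have proved, an \'etale map to $Y\times\CC^l$ factors locally through an \'etale map $\CC^{n+l}\to Y\times\CC^l$. Lemma \ref{lem:line} for the target $\CC^{n+l}$ then shows that both steps apply to $Y\times\CC^l$.

Let $f$ be a holomorphic map to $Y$ near a compact convex set $Q\subset\CC^l$. As $f^*TY$ is trivial, $f$ extends to a map $F(z,v)$ such that $(z,v)\mapsto(F(z,v),z)$ is \'etale near $Q\times\{0\}\subset\CC^{l+n}$. Approximate this map by entire maps, set $v=0$ and project to $Y$. This is the convex approximation property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
We follow the usual induction of \cite{F03,AFRW}, applying (A) and (B) in $S$. All bumps and core discs are taken disjoint from the original set $A$, so $f$ maps them to $Y=X\setminus K$. Let $A_1$ be the set reached so far.

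Consider a bump $B$ with attaching set $C$. For maps, embed $f$ near $A_1$ in a dominating spray. Since $Y$ is Oka, the spray can be approximated over $C$ by sprays over $B$ with values in $Y$. Then glue the two sprays \cite[Section 5.9]{F17}.

For immersions, extend $f$ to an \'etale map on a neighbourhood of the zero section of its normal bundle over $A_1$. This bundle is trivial near $C$, so it extends trivially over $B$. By Theorem \ref{thm:etale}, the \'etale map is a limit, on a fixed neighbourhood of $C\times\{0\}$, of \'etale maps $\CC^n\to Y$. Glue in the total space and restrict to the zero section.

In both cases the new map sends $B$ into $Y$. Since $B$ deformation retracts to $C$, the new map is the end of a deformation relative to $(A,K)$.

Consider a core disc $E$, of dimension at most $d$. For maps we apply Mergelyan's theorem. For immersions, note that the space of injective linear maps $\CC^d\to\CC^n$ is $2(n-d)$-connected and $d\leq2(n-d)$. So $df$ extends over $E$ as an injective complex linear map $TS\to f^*TX$. Complex linear independence of the partial derivatives is an ample relation. By convex integration, a $\mathcal C^0$-small change of $f$, fixed near $A_1$, makes $df$ complex linear and injective along $E$. Mergelyan's theorem in the $\mathcal C^1$ topology then gives an immersion near $A_1\cup E$; see \cite[Section 6]{F03} and \cite{FS}.

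Finally, cut off the resulting homotopy outside a neighbourhood of $A'$.
\end{proof}

\section{Lifting in the non-critical case}

In Sections \ref{sec:noncrit}--\ref{sec:imm} the Stein manifold $X$ is arbitrary and $d<n$.\label{sec:noncrit} We now enlarge the compact $K$.

\begin{proposition}\label{prop:noncrit}
Let $(f,A,K)$ be admissible and let $K\subset K'$ be a non-critical pair. Then $f$ can be deformed relative to $(A,K)$ to a map $f'$ such that $(f',A',K')$ is admissible for some $A'\supset A$. Both $A'$ and the support of the deformation can be kept in any given neighbourhood of $A\cup f^{-1}(K')$.
\end{proposition}

This is essentially contained in \cite{DF}. We derive it from a lemma whose uniform constant is needed later. Sums of peak functions have long been used to construct proper maps, and the globalization below resembles that of Donaldson \cite{Do}.

A \emph{round domain} in a Stein manifold is a set $D=\{|\iota|<1\}$, where $\iota$ is a proper holomorphic embedding into some $\CC^\nu$ and $1$ is a regular value of $|\iota|$. Every Runge compact has a basis of round neighbourhoods. To see this, append high powers of separating functions to a small multiple of an embedding.

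\begin{lemma}\label{lem:peak}
For all $m,\mu\in\mathbb N$ there is $\eta>0$ with the following property. Let $D$ be a round domain, and let $M\subset bD$ be the image of an at most $\mu$-to-one immersion of a closed manifold of dimension $k<2m$. Let $M'\subset M$ be compact, and let $H$ be a continuous Hermitian vector bundle of rank $m$ over a neighbourhood $U$ of $M'$ in $\ol D$. Let $F$ be a holomorphic map to $X$ near $\ol D$. Let $G$ be a continuous map from the closed unit ball bundle of $H$ to $X$, holomorphic on the fibres, with $G(z,0)=F(z)$.

Then for each $\eps>0$ there are a continuous section $\xi$ of $H$ with compact support in $U$ and a holomorphic map $F'$ near $\ol D$ such that
\[
|\xi|\leq1,\qquad|\xi|\geq\eta\ \text{ on }M',\qquad\dist\big(F'(z),G(z,\xi(z))\big)<\eps\ \text{ on }\ol D.
\]
Outside $U$ we read $G(z,\xi(z))$ as $F(z)$.
\end{lemma}

\begin{proof}
Regard $\ol D$ as a subset of the closed unit ball of $\CC^\nu$. Shrinking $U$, regard $H$ as a subbundle of $U\times\CC^l$. Constants $C$ depend only on $m$ and $\mu$. For $s\leq r$ and $r$ sufficiently small, an $s$-separated subset of $M$ has at most $C(r/s)^k$ points in a ball of radius $r$.

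Let $h>0$ be small and let $\mathcal P$ be a maximal $h$-separated subset of $M'$. For $p\in\mathcal P$ put
\[
\phi_p(z)=\exp\big(h^{-2}(\langle z,p\rangle-1)\big).
\]
Then $|\phi_p(z)|\leq\exp(-|z-p|^2/2h^2)$ on $\ol D$, with equality on $bD$. Hence $\sum_p|\phi_p|\leq C$. For fixed $R$ and small $h$, the terms with $|z-p|>Rh$ contribute at most $Ce^{-R^2/4}$.

Choose independent random vectors $v_p$, uniformly distributed in the unit balls of the fibres $H_p$, and put $\zeta=\sum v_p\phi_p$. For a small $\eta_0>0$ let $R=\log(1/\eta_0)$, and let $\zeta_p$ be the sum of the terms with $|p'-p|\leq Rh$. Then $|\zeta-\zeta_p|<\eta_0$ on $M_p=M\cap\ol B(p,h)$.

Write $\zeta_p/\phi_p=v_p+u$, where $u$ does not depend on $v_p$. If $|p'-p|=rh$, then on $\ol B(p,h)$ the function $\phi_{p'}/\phi_p=\exp(h^{-2}\langle z,p'-p\rangle)$ has gradient at most $h^{-1}re^{r-r^2/2}$. So $u$ is $(C/h)$-Lipschitz there, and $u(M_p)$ is covered by $C\eta_0^{-k}$ balls of radius $C\eta_0$. Consequently the event that $|\zeta_p|<2\eta_0$ somewhere on $M_p$ has probability at most $C\eta_0^{2m-k}\leq C\eta_0$. This event is mutually independent of all but $CR^k$ of the others.

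The Lov\'asz local lemma \cite{AS} says that if each of finitely many events has probability at most $\varrho$ and is mutually independent of all but $N$ others, and $e\varrho(N+1)\leq1$, then with positive probability none occurs. Its hypothesis holds once $\eta_0$ is small in terms of $m$ and $\mu$. After dividing the $v_p$ by a constant, we have $|\zeta|\leq1/2$ on $\ol D$ and $|\zeta|\geq2\eta$ on $M'$, with $\eta=\eta(m,\mu)$.

For every continuous function $a$ on $\ol D$,
\begin{equation}\label{eq:conc}
\sum_p|a(z)-a(p)|\,|\phi_p(z)|\longrightarrow0\quad\text{uniformly on $\ol D$ as }h\to0.
\end{equation}
Let $\Pi_z$ be the orthogonal projection to $H_z$, multiplied by a cutoff function which has compact support in $U$ and equals $1$ near $M'$. Put $\xi=\Pi\zeta$. By \eqref{eq:conc}, $\xi-\zeta\to0$, so $|\xi|\geq\eta$ on $M'$ for small $h$.

In the Euclidean space containing $X$, expand
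\[
G(z,\Pi_zw)=F(z)+\sum_{|\alpha|\geq1}a_\alpha(z)w^\alpha.
\]
The coefficients are continuous, and the homogeneous expansion converges uniformly on $\ol D\times\{|w|\leq1/2\}$. Truncate it and substitute $w=\zeta(z)$. By \eqref{eq:conc}, each product $a_\alpha\zeta_j$ is uniformly close to the holomorphic map $\sum_pa_\alpha(p)v_{p,j}\phi_p$. Hence every term $a_\alpha\zeta^\alpha$ is close to a holomorphic map. Composing the resulting sum with $\mathrm r$ gives $F'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noncrit}]
Write $K=\{\tau\leq a\}$ and $K'=\{\tau\leq b\}$, and choose $b'>b$ close to $b$. For $x$ near $\{a\leq\tau\leq b'\}$ there are holomorphic maps $\gamma_x$ from the unit ball of $\ker\partial\tau_x$ to $X$, depending continuously on $x$, such that
\[
\gamma_x(0)=x,\qquad\tau(\gamma_x(v))\geq\tau(x)+c|v|^2
\]
with a fixed $c>0$. For instance, take $\gamma_x(v)=\mathrm r(x+\delta v-\delta^2q_x(v)\nu_x)$ with small $\delta$. Here $\partial\tau(\nu_x)=1$, and $q_x$ is the holomorphic quadratic Taylor term of $\tau\circ\mathrm r$ at $x$.

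Let $D$ be a small round neighbourhood of $A$ and put $F=f|_{\ol D}$. Apply Lemma \ref{lem:peak} with
\[
m=n-1,\quad M=bD,\quad M'=M\cap\{\tau\circ F\leq b'\},\quad G(z,v)=\gamma_{F(z)}(v),
\]
and with $U$ disjoint from $A$. Up to an arbitrarily small error, the map does not change on $A$, the function $\tau\circ F$ decreases nowhere, and it increases by at least $c\eta^2$ on $M'$. The first two statements also hold along the homotopy $G(z,t\xi(z))$. After a number of repetitions which is known in advance, we have $F(bD)\cap K'=\emptyset$.

Extend the homotopy over a thin outer collar of $bD$, with values in $X\setminus K$. The part of the preimage of $K'$ outside $D$ is compact and is mapped into $K'\setminus K$. Remove it by applying the gradient flow of $\tau$ near this part. For $A'$ take a sublevel set of $|\iota|$ slightly smaller than $\ol D$.
\end{proof}

\section{Lifting in the critical case}\label{sec:crit}

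In low codimension the boundary of the source cannot be moved off a core disc by general position. We prove the following instead.

\begin{proposition}\label{prop:crit}
Let $(f,A,K)$ be admissible, let $\BB\Subset X$ be a coordinate ball, and let $E\subset\RR^n\cap\BB$ be compact. Then $f$ can be approximated uniformly on $S$ by maps $f'$ such that $(f',A',K\cup E)$ is admissible for some $A'\supset A$. Both $A'$ and $\{f'\neq f\}$ can be kept relatively compact in any given neighbourhood of $A\cup f^{-1}(\ol\BB)$.
\end{proposition}

We first absorb the preimage of $\RR^n$ into the set where the map is holomorphic. The next lemma is a variant of results in \cite{FRo,LW}.

\begin{lemma}\label{lem:generic}
Let $A\subset S$ be a Runge compact, and let $\Pi$ be a closed cube in a totally real affine subspace of dimension $d-1$ of a small coordinate ball. For a residual set of smooth embeddings $e$ in a $\mathcal C^1$-neighbourhood of the inclusion of $\Pi$, the set $A\cup e(\Pi)$ is Runge.
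\end{lemma}

\begin{proof}
The case $d=1$ is trivial. Otherwise we may assume that $\Pi\subset\RR^{d-1}\times\{0\}$, and we write $e=(e',e_d)$. For $e$ near the inclusion, both $e$ and $e'$ are totally real embeddings with polynomially convex image, since the images are graphs with small Lipschitz constant.

Let $T$ run through a countable basis of compact neighbourhoods in $S\setminus A$. Let $O_T$ be the set of $e$ such that the hull of $A\cup e(\Pi)$ misses $T$. It is open, so a generic $e$ lies on the boundary of no $O_T$.

Take such an $e$ and a point $x\notin A\cup e(\Pi)$. Choose disjoint Runge neighbourhoods of $e(\Pi)$ and of $x$ whose union is Runge, and choose $T\ni x$ inside the second one. Approximate $e_d$ in $\mathcal C^\infty$ by $p\circ e'$, where $p$ is a polynomial. Then choose $g\in\mathcal O(S)$ close to $z_d-p(z')$ on the first neighbourhood and close to $1$ on $T$. By the implicit function theorem there is an embedding $\tilde e$ close to $e$ with $g\circ\tilde e=0$. The hull of $A\cup\tilde e(\Pi)$ lies in $A\cup\{g=0\}$, so $\tilde e\in O_T$. Hence $e\in\ol{O_T}$, and therefore $e\in O_T$.
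\end{proof}

\begin{lemma}\label{lem:sponge}
In the situation of Proposition \ref{prop:crit}, for every $\eps>0$ there are a Runge compact $A_1\supset A$ and continuous maps $f_h,f_c:S\to X$, both $\eps$-close to $f$, such that $f_h$ is holomorphic near $A_1$ and $f_c^{-1}(\RR^n\cap\ol\BB)\subset A_1^\circ$. All changes take place in a given neighbourhood of $A\cup f^{-1}(\ol\BB)$.
\end{lemma}

\begin{proof}
Cover a compact neighbourhood of $f^{-1}(\ol\BB)$ by finitely many compacts $T$, each in a small coordinate ball. The condition $f_c(T\setminus A_1^\circ)\cap\RR^n\cap\ol\BB=\emptyset$ is stable under small changes of $f_c$ and under enlargement of $A_1$. So it suffices to achieve it for one $T$ at a time, starting from $f_h=f_c=f$ and $A_1=A$.

In the chart take a fine cubical lattice, spanned by a real basis of $\CC^d$ in which any $d$ vectors are complex independent. Its $(d-1)$-faces are totally real. The complement of the $(d-1)$-skeleton retracts onto the $d$-skeleton of the dual lattice, by a map which moves points by at most the diameter of a cell.

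Treat the $(d-1)$-faces near $T$ one by one. By Lemma \ref{lem:generic}, a small perturbation of the lattice by a diffeomorphism makes the union of $A_1$ with the given face Runge. Mergelyan's theorem makes $f_h$ holomorphic near this union, and we replace $A_1$ by a Runge neighbourhood of it. If each perturbation is small enough, the earlier faces stay in $A_1^\circ$.

Since $d<n$, a small change of $f_c$ makes it miss $\RR^n\cap\ol\BB$ on the dual $d$-skeleton near $T$. Now precompose $f_c$ with a continuous map of $S$ which is close to the identity, is supported near $T$, and equals the retraction on $T\setminus A_1^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
Fix a concentric ball $\BB'$ with $E\subset\BB'\Subset\BB$. Let $a>0$ be small compared with the required accuracy, with the distance from $f(S\setminus A^\circ)$ to $K$, and with the gaps between $E$, $b\BB'$ and $b\BB$. Let $\eta=\eta(n-1,1)$ be the constant of Lemma \ref{lem:peak}. Apply Lemma \ref{lem:sponge} with $\eps\ll a^2\eta^2$, and choose a round neighbourhood $D$ of $A_1$ such that $f_h$ is holomorphic near $\ol D$. It is essential that $\eta$ does not depend on $D$.

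Put $M=bD$ and $M'=M\cap f_c^{-1}(\ol{\BB'})$. Near $M'$ the vector $y=\im f_c\in\RR^n$ does not vanish. Put $e=y/|y|$ and $H_z=\{v\in\CC^n:v\cdot e(z)=0\}$, where the dot denotes the bilinear product. Define
\[
G(z,v)=f_h(z)+av+ia^2(v\cdot v)\,e(z),
\]
and let $G_c$ be given by the same formula with $f_c$ in place of $f_h$. If $av=v'+iv''$ with $v',v''$ real, then $v''\perp e$ and
\[
\im G_c=v''+\big(|y|+|v'|^2-|v''|^2\big)e.
\]
As $|v''|\leq1$, it follows that
\begin{equation}\label{eq:parab}
3\,|\im G_c(z,v)|\geq|y(z)|+a^2|v|^2>0.
\end{equation}

Let $\xi$ and $F'$ be given by Lemma \ref{lem:peak}. By \eqref{eq:parab}, the homotopy $G_c(z,t\xi(z))$, $z\in bD$, misses $E$. Its final map has distance at least $a^2\eta^2/3$ from $E$ in the chart. On $M'$ this follows from \eqref{eq:parab}, and elsewhere it follows from the choice of $a$. This final map is $O(\eps)$-close to $F'$. Hence $F'|_{bD}$ is homotopic to $f_c|_{bD}$ in $X\setminus E$, through maps which are $O(a)$-close to $f$.

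Define $f'$ to be $F'$ on $\ol D$, this homotopy on a thin outer collar, and $f_c$ elsewhere. Then $f'$ is $O(a)$-close to $f$, and the preimage of $K\cup E$ is a compact subset of $D$. Choose $A'$ as in the proof of Proposition \ref{prop:noncrit}.
\end{proof}

Together with (B), the last two propositions give the following.

\begin{corollary}\label{cor:lift}
Let $K\subset L$ be regular sublevel sets of an exhaustion as in \textup{(B)}, and let $(f,A,K)$ be admissible. Then $f$ can be deformed relative to $(A,K)$ to a map $f'$ such that $(f',A',L)$ is admissible for some $A'\supset A$. Both $A'$ and the support can be kept in any given neighbourhood of $A\cup f^{-1}(L)$.
\end{corollary}

\section{Lifting immersions}\label{sec:imm}

Corollary \ref{cor:lift} may create points where $df$ is not injective. We call them \emph{singular points}, and their images \emph{singular values}. In this section we assume that $n\geq\max\{3d/2,d+3\}$.

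A proper continuous map $f:S\to X$ is \emph{regular over} a Runge compact $L$ if $f^{-1}(L)$ is Runge and $f$ is a holomorphic immersion near it. It is then regular over all Runge compacts in some neighbourhood of $L$.

\begin{proposition}\label{prop:imm}
Let $(f,A,K)$ be admissible, and suppose that $f$ is regular over a Runge compact whose interior contains $K\cup f(A)$. Then for every Runge compact $L$, the map $f$ can be deformed relative to $(A,K)$ to a map which is regular over $L$.
\end{proposition}

The local step is carried out in $\CC^n$. We first lift, and then move the singular values away by an automorphism. The second part uses a bracket identity of Kaliman and Kutzschebauch \cite{KK}; a similar avoidance of subvarieties appears in \cite{F03}.

\begin{lemma}\label{lem:local}
Let $D=\{\sigma<1\}\subset\CC^n$ be a round domain, where $\sigma=c|x|^2+\sum_j|e^{\ell_j(x)}|^2$ with $c>0$ and $\ell_j$ affine. Let $f$ be a proper holomorphic immersion of a $d$-dimensional manifold into a neighbourhood of $\ol D$, transverse to $bD$, with image $V$. Suppose that $D$ contains the graph of a polynomial map $s:\CC\to\CC^{n-1}$ over a compact convex set $\Gamma$. Given $\eps>0$ and compacts $Q^*\subset D\cap\{x_1\in\Gamma^\circ\}$ and $B^*\subset\CC^n$, there is a holomorphic map $\psi:D\to\CC^n$ such that:
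\begin{enumerate}
\item $\psi_1(x)=x_1$;
\item $\psi\circ f$ is proper on $f^{-1}(D)$ and has no singular values in $B^*$;
\item $|\psi(x)-x|<\eps$ if $x\in Q^*$, and also if $x\in V$ and $\psi(x)\in Q^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=(x_1,x')=(x_1,x_2,x'')$ and $M=V\cap bD$. Choose $c_0<c_1<1$ such that $Q^*$ and the graph lie in the interior of $Q_0=\{\sigma\leq c_0\}$.

\emph{1. Lifting.} Start with $F=\id$. The points where $\partial_{x'}\sigma=0$ form a smooth graph over the $x_1$-plane. After a small translation of $F'$, the set $F(M)$ misses this graph. Apply Lemma \ref{lem:peak} to $F'$ with $H_z=\ker\partial_{x'}\sigma(F(z))$ and $G(z,v)=F'(z)+v$. By convexity, $\sigma\circ F$ increases by at least $c\eta^2$ on $M$ and decreases nowhere, up to a small error. After finitely many repetitions, $F$ is still close to the identity on $\{\sigma\leq c_1\}$ and has $\sigma\circ F>c_0$ on the rest of $\ol D$, while $|F|>1+\max_{Q_0}|x|$ on $M$.

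Now keep $F_1$ and $F_2$ fixed, and repeat the procedure infinitely often for $F''$ and the function $|x''|^2$. This is possible because the bundle $H$ has rank $n-3\geq d$. At the $j$-th step we get $|F''|^2>j\eta^2/2$ on $M$, and hence on $V$ outside a compact subset of $D$. All later steps approximate on that compact, and we choose the errors with a small sum. We also require these compacts to exhaust $D$.

The limit $F:D\to\CC^n$ has $F_1=x_1$, the component $F_2$ is bounded, and $F$ is proper on $V\cap D$. Since $|F|$ has decreased nowhere by more than the errors, any $x\in V$ with $F(x)\in Q_0$ lies in $\{\sigma\leq c_1\}$. There we may assume that $F$ is $\mathcal C^1$-close to the identity. The singular values of $F\circ f$ therefore form a closed analytic set $\Sigma\subset\CC^n\setminus Q_0$ of dimension at most $n-3$, on which $x_1$ and $x_2$ are bounded.

\emph{2. Removing $\Sigma$.} Let $\mathfrak g$ be the Lie algebra generated by the complete holomorphic vector fields which annihilate $x_1$ and vanish on $\Sigma$. If $v=(0,v_2,v'')$ with $v_2\neq0$, then the projection along $v$ is proper on $\Sigma$. Given $x\notin\Sigma$, the line $x+\CC v$ misses $\Sigma$ for generic such $v$. So there is a $v$-invariant entire function which vanishes on $\Sigma$ but not at $x$.

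Choose a basis of $\{0\}\times\CC^{n-1}$ consisting of such vectors, with linear coordinates $y_i$ and corresponding functions $h_i$. For $i\neq j$, $\partial_ia=0$ and $\partial_jb=0$, we have
\[
[a\partial_i,\,by_i\partial_j]-[ay_i\partial_i,\,b\partial_j]=ab\,\partial_j,
\]
and the four fields on the left are complete. Taking $a$ and $b$ to be monomial multiples of $h_i$ and $h_j$, we see that $\mathfrak g$ contains $p\,h_ih_j\partial_j$ for every polynomial $p$. The fields $h_ih_j\partial_j$ span $\{0\}\times\CC^{n-1}$ at $x$. By Cartan's Theorem B and the Oka--Weil theorem, every holomorphic field annihilating $x_1$ near $Q_0$ is a limit there of fields in $\mathfrak g$.

Translate $s$ slightly so that its entire graph misses $\Sigma$. The flow
\[
\lambda_t(x)=\big(x_1,\ s(x_1)+e^{-t}(x'-s(x_1))\big),\qquad t\geq0,
\]
maps $Q_0\cap\{x_1\in\Gamma\}$ into itself. Fix $t$ so large that $\lambda_t(B^*)\cap\Sigma=\emptyset$. Flows of fields in $\mathfrak g$ are limits of compositions of flows of its generators \cite[Section 4.8]{F17}. So $\lambda_t$ is approximated on $Q_0\cap\{x_1\in\Gamma\}$ by automorphisms $\Theta$ which preserve $x_1$ and fix $\Sigma$ pointwise. Put $\psi=\lambda_t^{-1}\circ\Theta\circ F$. The singular values of $\psi\circ f$ form the set $\lambda_t^{-1}(\Sigma)$, which misses $B^*$. Property (3) holds because $\lambda_t^{-1}\circ\Theta$ is close to the identity on a neighbourhood of $Q^*$.
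\end{proof}

\begin{lemma}\label{lem:cap}
Let $L\subset L\cup B$ be a convex bump in $X$, with $C\subset B\subset B^+$ as in \textup{(A)}. Let $Q'$ be compact and convex with $C\subset Q'\subset B$, and let $Q=Q'\cap\{\re x_1\leq0\}$, where $\re x_1<0$ on $C$. If $f$ is regular over $L\cup Q$, then a compactly supported homotopy takes $f$ to a map regular over $L\cup Q'$. Apart from arbitrarily small displacements, the homotopy moves values only within the complement of $L$.
\end{lemma}

\begin{proof}
\emph{1. Choices.} Put $Q_+=Q'\cap\{\re x_1\geq0\}$, which we may assume nonempty. Choose a neighbourhood $D$ of $Q$ as in Lemma \ref{lem:local}, so small that $f$ is regular over all Runge compacts in a neighbourhood of $L\cup\ol D$. We also require that $\ol D\cap\{\re x_1\geq-\delta_0\}$ lie in the interior of $B^+$ and that $\re x_1<-\delta_0$ on $C$, for some $\delta_0>0$.

The projection of $Q\cap Q_+$ to the $x_1$-plane is a segment. Over it, $D$ has a continuous section, and hence a polynomial one. This remains a section over a compact convex neighbourhood $\Gamma$ of the segment.

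Take $0<\delta<\delta_0/3$ and a compact convex neighbourhood $\Gamma'\subset\{\re x_1>-\delta\}$ of the projection of $Q_+$. Put
\[
D'=\ol D\cap\{x_1\in\Gamma'\},\qquad\tilde Q=\conv(Q\cup D'),\qquad Z=\conv(Q'\cup D')\subset B^+.
\]
A point of $Z$ with $x_1\notin\Gamma'$ is a convex combination of a point of $D'$ and a point of $Q$, with positive weight on the latter. So it lies in $D$. If $\delta$ and $\Gamma'$ are small enough, the compact
\[
\big(Z\cap\{-3\delta\leq\re x_1\leq-\delta\}\big)\cup\big(Q\cap\{\re x_1\geq-3\delta\}\big)
\]
has a compact neighbourhood $Q^*$ in $D\cap\{x_1\in\Gamma^\circ\}$. Let $\psi$ be given by Lemma \ref{lem:local}, with $B^*$ a neighbourhood of $B^+$. Below, $o(1)$ refers to $\eps\to0$, and $T^r$ is the closed $r$-neighbourhood of a set $T$.

\emph{2. Gluing.} The sets
\[
\mathcal A=L\cup(Z\cap\{\re x_1\leq-\delta\}),\qquad\mathcal B=Z\cap\{\re x_1\geq-2\delta\}
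\]
form a Cartan pair whose intersection lies in the interior of $Q^*$. By Theorem \ref{thm:split} in the opposite order, we have $\alpha=\beta\circ\psi$ near the intersection. Here $\alpha$ and $\beta$ are injective and $o(1)$-close to the identity on fixed neighbourhoods of $\mathcal A$ and $\mathcal B$. Define the compacts
\[
N_r=f^{-1}(\mathcal A^r)\cup(\psi\circ f)^{-1}(\mathcal B^r).
\]
Fix a small $r_0>0$, independent of $\eps$. By property (1) of $\psi$, a point in both parts of $N_{r_0}$ is mapped by $f$ near $\mathcal A\cap\mathcal B$. So $\alpha\circ f$ and $\beta\circ\psi\circ f$ define a holomorphic immersion $g$ near $N_{r_0}$.

Put $A_0=\{z\in N_{r_0}:g(z)\in L\cup Q'\}$. Since $L\cup Q'\subset\mathcal A\cup\mathcal B$, property (3) gives $A_0\subset N_{o(1)}$.

\emph{3. The set $A_0$ is Runge.} We claim that $f(A_0)\subset(L\cup\tilde Q)^{o(1)}$. This is clear on the first part of $N_{r_0}$. On the second part, either $f_1(z)\in\Gamma'$, in which case $f(z)\in D'$, or $\psi(f(z))$ is $o(1)$-close to $Q$ and lies in $Q^*$, in which case (3) applies. Since $f^{-1}(L\cup\tilde Q)$ is Runge, the hull $\hat A_0$ is also mapped into $(L\cup\tilde Q)^{o(1)}$.

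Let $H$ be the part of $\hat A_0$ mapped near $\tilde Q$ with $\re f_1\geq-2\delta$. The rest of $\hat A_0$ lies in $f^{-1}(\mathcal A^{o(1)})$. On $H\cap A_0$ and on the relative boundary of $H$ in $\hat A_0$, we have $\sigma\circ f<1$ and $\psi\circ f\in\mathcal B^{o(1)}$. Apply Rossi's principle first to $\sigma\circ f$ and then to $\dist(\psi\circ f,\mathcal B)$, taken in the chart. It gives the same two statements on all of $H$. Thus $g$ is holomorphic near $\hat A_0$. As $L\cup Q'$ is Runge, $g(\hat A_0)\subset L\cup Q'$, and so $\hat A_0=A_0$.

\emph{4. The homotopy.} Join $f$ to $g$ on $N_{r_0}$ by a homotopy which is $o(1)$-small on the first part and follows segments in the chart on the second. These segments lie near $B^+\cap\{\re x_1\geq-3\delta\}$, and hence outside $L$. Cut off the homotopy by a function which equals $1$ on $N_{r_0/2}$ and is supported in the interior of $N_{r_0}$.

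For the resulting map, the preimage of $L\cup Q'$ is the union of $A_0$ and a disjoint compact which is mapped into $Q'\setminus C$. Near this compact, push the values radially away from an interior point of $C$ until they have just left $Q'$. This takes place in $B^+\setminus C$. The final map has preimage $A_0$ and equals $g$ near it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:imm}]
We use (A) and (B) in $X$, starting from the given Runge compact. Suppose that $f$ is regular over $L_1$.

Let $L_1\subset L_1\cup B$ be a bump. Intersecting $B$ successively with finitely many half-spaces which contain $C$ in their interiors, we reach a convex set $Q$ so close to $C$ that $f$ is regular over $L_1\cup Q$. Lemma \ref{lem:cap} removes these half-spaces one at a time.

Let $E$ be a core disc attached to $L_1$. Apply Proposition \ref{prop:crit} with a small Runge neighbourhood of $f^{-1}(L_1)$. The new map is still an immersion over $L_1$. In general position its singular locus has complex dimension at most $2d-n-1$. Since $2(2d-n-1)<n$, we may also assume that the singular values miss $E$. Then the map is regular over $L_1\cup E$.

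All these homotopies are deformations relative to $(A,K)$, because $K\cup f(A)$ stays in the interior of $L_1$.
\end{proof}

The following lemma supplies the hypothesis of Proposition \ref{prop:imm}.

\begin{lemma}\label{lem:hull}
Let $\rho$ be a smooth plurisubharmonic exhaustion of $S$, and put $A=\{\rho\leq0\}$. Let $K\subset L$ be Runge compacts in $X$, with $L$ a regular sublevel set of an exhaustion as in \textup{(B)}. Suppose that $(f,A,K)$ and $(f,A',L)$ are admissible, that $K\cup f(A)\subset L^\circ$ and $A'\subset\{\rho<2\}$, and that $f$ is a holomorphic immersion near $\{\rho\leq1\}\subset A'$. Then, after an arbitrarily small perturbation, $f$ is regular over the hull of $K\cup f(A)$.
\end{lemma}

\begin{proof}
Put $f$ in general position near $A'$. Pairs consisting of a singular point and another point with the same image have expected dimension $3d-2n-1<0$, so there are none. Triples of distinct points with the same image have expected dimension $3d-2n\leq0$, so they give only a finite set $V_3$ of values in $L^\circ$.

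The set $V=f(S)\cap L^\circ$ is analytic in the Runge Stein domain $L^\circ$, and $K\cap V\subset f(A)$. By Rossi's principle, the hull of $K\cup f(A)$ is $K\cup\widehat{f(A)}$. Neither $K$ nor $f(A)$ contains a singular value. It remains to prove the same for $\widehat{f(A)}$.

We use the following observation. Let $W'\subset W$ be analytic subsets of $L^\circ$, and let $T\subset W$ be compact. If $u$ is bounded, continuous and plurisubharmonic on $W\setminus W'$, and $u\leq0$ on $T\setminus W'$, then $u\leq0$ on $\hat T\setminus W'$. Indeed, let $h$ be holomorphic on $W$ with $h|_{W'}=0$ and $|h|\leq1$ on $T$. Then $\max\{u+\eps\log|h|,0\}$ is continuous and plurisubharmonic on $W$, so it vanishes on $\hat T$. Now let $\eps\to0$. (For plurisubharmonic functions on complex spaces, see \cite{FN}.)

Let $V_2\subset V$ be the set of multiple or singular values. It is the image, under a finite map, of the analytic set of pairs $(z,z')$ with $f(z)=f(z')\in L^\circ$ for which $z\neq z'$ or $z$ is singular. The observation, applied to $\rho\circ f^{-1}$ on $V\setminus V_2$, gives $\widehat{f(A)}\subset f(A)\cup V_2$. By Rossi's principle, $\widehat{f(A)}\setminus f(A)$ then lies in the hull of $f(A)\cap V_2$.

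On $V_2\setminus V_3$ the function
\[
u(f(z))=\rho(z)+\rho(z')-2
\]
is well defined and continuous. It is plurisubharmonic, because its pullback by the finite map is. It is nonpositive on $f(A)$, while at a singular value it equals $2\rho(z)-2>0$. A second application of the observation completes the proof.
\end{proof}

\section{Main theorem and applications}

\begin{theorem}\label{thm:main}
Let $X$ be a Stein manifold of dimension $n$ with the density or volume density property, let $S$ be a Stein manifold of dimension $1\leq d<n$, and let $f:S\to X$ be continuous.
\begin{itemize}
\item[(a)] The map $f$ is homotopic to a proper holomorphic map.
\item[(b)] If $n\geq\max\{3d/2,d+3\}$, this map can be chosen to be an immersion.
\item[(c)] It can be chosen to be an immersion if $n\geq2d$, and an embedding if $n>2d$.
\end{itemize}
If $f$ is proper, then the homotopy can be chosen proper.
\end{theorem}

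\begin{proof}
Fix an exhaustion $\tau$ of $X$ as in (B).

\emph{1. Reduction to proper maps.} A regular superlevel set of $\tau$ is obtained from any higher one by attaching cells of dimension at least $n$, whereas $S$ has the homotopy type of a complex of dimension at most $d<n$. Hence there is a homotopy $f_t$, $0\leq t<\infty$, with $f_0=f$ and $\inf_S\tau\circ f_t\to\infty$. If $\rho\geq0$ is an exhaustion of $S$, then $z\mapsto f_{\rho(z)}(z)$ is proper and homotopic to $f$.

So let $f$ be proper. After a compactly supported homotopy, $f$ misses a small sublevel set $K_0$ around the minimum of $\tau$, and it is a holomorphic embedding near a small closed ball $A_0$. We construct admissible triples $(f_j,A_j,K_j)$ with $f_0=f$ such that:
\begin{itemize}
\item the sets $A_j\subset A_{j+1}^\circ$ exhaust $S$;
\item the $K_j$ are regular sublevel sets of $\tau$ which exhaust $X$;
\item $f_{j+1}$ is a deformation of $f_j$ relative to $(A_j,K_j)$.
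\end{itemize}

\emph{2. The inductive step in \textup{(a)} and \textup{(c)}.} Enlarge $A_j$ by Proposition \ref{prop:extend}, and then enlarge $K_j$ by Corollary \ref{cor:lift}. In case (c), general position makes $f_{j+1}$ an immersion or an embedding near $A_{j+1}$.

\emph{3. The inductive step in \textup{(b)}.} Here $f_j$ is an immersion near $A_j$. We write $f$ for each of the successive maps. Choose a smooth plurisubharmonic exhaustion $\rho$ such that $A=\{\rho\leq0\}$ is large and contains $A_j$ in its interior. By Proposition \ref{prop:extend}, make $f$ a holomorphic immersion near $A$.

Choose a regular sublevel set $L$ of $\tau$ with $K_j\cup f(A)\subset L^\circ$. Multiplying $\rho$ by a small positive constant, we arrange that $f^{-1}(L)\subset\{\rho<1\}$. By Proposition \ref{prop:extend} again, make $f$ a holomorphic immersion on a neighbourhood of $\{\rho\leq1\}$. Then apply Corollary \ref{cor:lift} to $K_j\subset L$, approximating on a smaller Runge neighbourhood of $\{\rho\leq1\}$. Both deformations can be supported in $\{\rho<2\}$, and the corollary gives $A'\subset\{\rho<2\}$.

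Lemma \ref{lem:hull} now makes $f$ regular over the hull of $K_j\cup f(A)$, and hence over a Runge neighbourhood of it. Proposition \ref{prop:imm} deforms $f$ relative to $(A,K_j)$ to a map $f_{j+1}$ which is regular over a large sublevel set $K_{j+1}\supset L$. Let $A_{j+1}$ be a small Runge neighbourhood of $f_{j+1}^{-1}(K_{j+1})\supset A$.

\emph{4. The limit.} If the errors decrease rapidly enough, the maps $f_j$ converge locally uniformly to a holomorphic map, which is an immersion or an injective immersion in the respective cases. The concatenated homotopies converge as well. From the $j$-th stage on, and also in the limit, they send $S\setminus A_j$ into $X\setminus K_j^\circ$. Before that stage they differ from $f_0$ only on a compact set. So the limit map and the homotopy are both proper.
\end{proof}

Without properness, we can also treat the equidimensional case.

\begin{theorem}\label{thm:hprinciple}
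Let $X$ be a Stein manifold of dimension $n\geq2$ with the density or volume density property, and let $S$ be a Stein manifold with $\dim S\leq n$. A continuous map $f:S\to X$ is homotopic to a holomorphic immersion if and only if there is an injective map of complex vector bundles $TS\to f^*TX$. In particular, every parallelizable Stein $n$-fold immerses holomorphically into $\CC^n$.
\end{theorem}

\begin{proof}
Necessity is clear. For the converse, run the proof of Proposition \ref{prop:extend} with $K=\emptyset$ along an exhaustion of $S$. Properness of $f$ is not needed there. Carry along an injective bundle map which equals $df$ near the part already treated. This survives a bump, since $B$ deformation retracts to $C$. On a core disc it supplies the extension of $df$, which was the only use of the hypothesis $n\geq3d/2$. The relation remains ample for $d=n$, since the complement of a complex hyperplane is connected and has the whole space as its convex hull. With rapidly decreasing errors, the limit is a holomorphic immersion homotopic to $f$.
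\end{proof}

Finally, we extend the theorem of \cite{AW} on proper harmonic maps from open Riemann surfaces to $\RR^2$, using their argument.

\begin{corollary}
Every Stein manifold of dimension $d\geq1$ admits a proper pluriharmonic map into $\RR^{d+1}$.
\end{corollary}

\begin{proof}
The manifold $(\CC^*)^{d+1}$ has the volume density property \cite{V}. Compose a proper holomorphic map from Theorem \ref{thm:main}(a) with $(\log|x_1|,\dots,\log|x_{d+1}|)$.
\end{proof}

\end{document}
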